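\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\ve}{\varepsilon}

\title{Theta sums and critical zeros for quartic number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Hecke $L$-function of every quartic number field has infinitely many zeros on the critical line. No condition is placed on the signature, the Galois group, the conductor or the infinity type. The same is shown for every cuspidal representation of $\GL_2$ over a quadratic field, and for symmetrized ideal class zeta functions of quartic fields with no real quadratic subfield.

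Integration over a fundamental domain for the units bounds the first moment of Hardy's function by the mean value of a theta sum in four variables. Such mean values can be too large by a logarithm. We show that there is no loss when the field has no real quadratic subfield.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An abelian $L$-function of a number field is a sum over lattice points taken modulo units. Shintani \cite{Sh} replaced the quotient by finitely many cones in the totally real case, and explicit signed cones are now available for every field with a real place \cite{DF} \cite{EF}. The aim of such descriptions is to learn things about $L$-functions that the functional equation alone does not reveal. They have mostly been used at integer points, most recently in the work of Radchenko and Wheeler \cite{RW} on Stark's conjecture. Here we use the lattice on the critical line.

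Hardy \cite{Ha} proved in 1914 that Riemann's zeta function has infinitely many zeros on that line. His theorem was carried over to Dirichlet $L$-functions (see \cite{Se}) and then to degree two. Wilton \cite{Wi} treated Ramanujan's $L$-function, Chandrasekharan and Narasimhan \cite{CN} the ideal classes of quadratic fields, and Hafner \cite{H1} \cite{H2} cusp forms of level one. A general statement in degree two is given in \cite{MSR}. In higher degree there are results on average over families of twists \cite{CIS} \cite{CKLT}. However, we have found in the literature no proof of Hardy's theorem for an individual primitive $L$-function of degree greater than two.

In this paper we prove Hardy's theorem for all Hecke $L$-functions of quartic fields. The precise statement is Theorem \ref{Main} in the next section.

Degree four presents a difficulty of principle. Hardy's method attaches to an $L$-function a real function $Z(t)$ with the same critical zeros, and shows that the integral of $Z$ over $t\asymp T$ is smaller than that of $|Z|$. This can fail in degree four, since a Hecke $L$-function of a biquadratic field may be a perfect square. One then expects both integrals to have order $T\log T$. A successful estimate must therefore be accurate to within a logarithm, and must be sensitive to the subfields.

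Our approach consists of two estimates, valid for a smooth weight $\psi\ge0$ that is not identically zero:
\begin{equation}\label{plan}
\frac1T\int |Z(t)|\psi(t/T)\,dt\longrightarrow\infty,\qquad
\frac1T\int Z(t)\psi(t/T)\,dt\ll1 .
\end{equation}
The first comes from the small primes and holds in any degree. For the second, we split the real algebra of the field into two planes, with norm forms $Q_1$ and $Q_2$. Hecke's integral over the units then leads to the theta sums
\begin{equation}\label{introtheta}
\sum_{|\xi|\ll M}\exp\!\big(2\pi i\,(c_1yQ_1(\xi)+c_2y^{-1}Q_2(\xi))\big)\qquad(M=\sqrt T).
\end{equation}
Here $\xi$ runs over an ideal, a smooth weight is understood, and $y$ is a coordinate on the fundamental domain. We need the mean of the absolute value of \eqref{introtheta} to be $O(M^2)$, which is exact square root cancellation.

As in the work of Buterus, G\"otze, Hille and Margulis \cite{BGHM}, a theta sum is controlled by the short vectors of a lattice moving under $\SL_2(\R)$. Their mean value theorem is sharp in five or more variables, and in four it loses a factor $M^\epsilon$. A similar endpoint occurs in the Oppenheim problem for signatures $(2,2)$ and $(2,1)$, where Eskin, Margulis and Mozes \cite{EMM2} and Kim \cite{Ki} overcame it by Diophantine conditions. In our case the loss can only come from four short vectors lying close to a special kind of subspace. We show that this is rare unless the field has a real quadratic subfield. When there is such a subfield, cusp forms on $\GL_2$ take the place of the theta sums.

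The theorem falls well short of giving a positive proportion of the zeros, and it has no bearing on Stark's conjecture. We do not treat cubic fields, whose real algebras are not sums of planes. In degree five or more, even square root cancellation in the theta sums would be too weak for our argument.

\section{Critical zeros}\label{Statement}

We write $\ex(x):=\exp(2\pi ix)$ and $\Gamma_\R(s):=\pi^{-s/2}\Gamma(s/2)$.

\subsection{The Dirichlet series}\label{Families}
Fix a number field $k$ of degree four. We consider three kinds of series $F(s)=\sum_n a_nn^{-s}$.

\smallskip
\noindent$\bullet$ The Hecke $L$-function $L(s,\chi)$ of a unitary character $\chi$ of $\A_k^*/k^*$.

\noindent$\bullet$ The sum $\zeta(s,\mathcal C)+\zeta(s,\mathcal C^*)$ of the zeta functions of two ideal classes of $k$ whose product is the class of the different.

\noindent$\bullet$ The $L$-function $L(s,\pi)$ of a unitary cuspidal automorphic representation $\pi$ of $\GL_2(\A_{k_0})$, where $m:=[k_0:\Q]\le2$.

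\smallskip
\noindent The degree of $F$ is $d=2m$, where we put $m:=2$ for the first two kinds. Each series converges absolutely for $\re(s)>1$, and continues meromorphically with polynomial growth in vertical strips. It has at most one pole, which lies on $\re(s)=1$.

\subsection{Hardy's function}
For some integer $q\ge1$, some $\mu_j\in\C$ and some $\omega$ with $|\omega|=1$, we have
$$
\Xi(s):=q^{s/2}\prod_{j=1}^d\Gamma_\R(s+\mu_j)\,F(s)=\omega\,\overline{\Xi(1-\bar s)}.
$$
For large $t$, let $\vartheta(t)$ be a continuous argument of $\omega^{-1/2}q^{it/2}\prod_j\Gamma_\R(\frac12+it+\mu_j)$. Then
$$
Z(t):=e^{i\vartheta(t)}F(\tfrac12+it)
$$
is real. By Stirling's formula there are real constants $\vartheta_0$ and $\kappa$ such that
\begin{equation}\label{Stirling}
e^{i\vartheta(t)}=e^{i\vartheta_0}\,t^{i\kappa}\Big(\frac t{2\pi ec}\Big)^{imt}\big(1+O(1/t)\big)\qquad\quad(c:=q^{-1/d}).
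\end{equation}
It will matter that $c$ is algebraic. We say that $F$ \emph{oscillates} if, for every $\epsilon>0$ and all sufficiently large $T$, it has a zero $\frac12+it$ of odd order with $T<t<(1+\epsilon)T$.

\begin{theo}\label{Main}
Let $k$ be any number field of degree four.

\noindent$(i)$ Every Hecke $L$-function $L(s,\chi)$ of $k$ has infinitely many zeros on the line $\re(s)=\frac12$. It oscillates unless $\chi$ factors through the norm to a real quadratic subfield of $k$.

\noindent$(ii)$ If $k$ has no real quadratic subfield, then $\zeta(s,\mathcal C)+\zeta(s,\mathcal C^*)$ oscillates for every ideal class $\mathcal C$.

\noindent$(iii)$ If $\pi$ is a unitary cuspidal representation of $\GL_2$ over $\Q$ or over a quadratic field, then $L(s,\pi)$ oscillates.
\end{theo}

Some exception in $(i)$ is necessary. Indeed, let $k_0\subset k$ be quadratic, and let $\chi_0$ be a character of $k_0$ whose ratio to its Galois conjugate is the character of $k/k_0$. Then $L(s,\chi_0\circ\Nm_{k/k_0})=L(s,\chi_0)^2$.

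Part $(i)$ covers all four-dimensional monomial Artin $L$-functions over $\Q$, as well as the $L$-function of the curve $y^2=x^5+1$. By the modularity theorem of \cite{FLS}, part $(iii)$ covers every elliptic curve over a real quadratic field.

The proof of Theorem \ref{Main} occupies two sections. In \S\ref{Lattices}, where no $L$-functions appear, we prove a mean value theorem for the successive minima of an algebraic lattice in $\R^8$. In \S\ref{Analysis} we prove the two estimates \eqref{plan}, deducing the second from that theorem when $k$ has no real quadratic subfield.

\section{Algebraic lattices on expanding horocycles}\label{Lattices}

\subsection{Preliminaries on representations}
Let $G:=\SL_2(\R)$, let $\|g\|=\|g^{-1}\|$ be the operator norm on $\R^2$, and put
$$
a_R:=\begin{pmatrix}R&0\\0&R^{-1}\end{pmatrix},\qquad u_y:=\begin{pmatrix}1&-y\\0&1\end{pmatrix}.
$$
Then $a_Ru_y=u_{R^2y}a_R$, and $\|u_y\|\le2$ for $|y|\le1$. We let $G$ act on $V_1:=\R^2\otimes\R^4$ through the first factor, and hence on $V_2:=\bigwedge^4V_1$. The letter $V$ stands for either space, and $N:=\dim V$. All exterior powers carry their standard Euclidean norms.

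Decompose $w\in\bigwedge^\ell V$ as $w=\sum_{n\ge0}w_n$, where $w_n$ is the isotypic component of highest weight $n$. The projections $w\mapsto w_n$ have rational matrices. For $R\ge1$ define
$$
\|w\|_R:=\max_n R^n|w_n|.
$$

\begin{lemm}\label{Rep}
For $g\in G$, $R\ge1$ and $\frac32\le\theta\le2$, the following hold with absolute implied constants.

\noindent$(i)$ $\ \|g\|^{-n}|w_n|\ll|gw_n|\ll\|g\|^n|w_n|$.

\noindent$(ii)$ $\ \sup_{0\le y\le1}|a_Ru_yw|\asymp\|w\|_R$.

\noindent$(iii)$ $\ \int_0^1|a_Ru_yw_n|^{-\theta/n}\,dy\ll R^{\theta-2}|w_n|^{-\theta/n}$, if $n\ge1$ and $w_n\ne0$.
\end{lemm}

\begin{proof}
Decomposing into irreducibles, we may assume $w\in\mathrm{Sym}^n\C^2$. Then $w=v_1\cdots v_n$ with $v_i\in\C^2$, and $|gw|\asymp\prod_i|gv_i|$. This gives $(i)$ and the upper bound in $(ii)$.

For a unit vector $v=(r,p)\in\C^2$, the set of $y\in[0,1]$ with $|r-yp|\le\delta$ has measure $O(\delta)$, and
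$$
|a_Ru_yv|\gg R\max\big(|r-yp|,R^{-2}\big).
$$
Hence for some $y$ we have $|a_Ru_yv_i|\gg R|v_i|$ for all $i$, which completes $(ii)$. Also $\int_0^1|a_Ru_yv|^{-\theta}dy\ll R^{-\theta}R^{2\theta-2}$, and H\"older's inequality gives $(iii)$.
\end{proof}

\subsection{Admissible lattices}
Let $S\subset V_2$ be the component of highest weight $4$, and $S'$ the sum of the other components, whose weights are at most $2$. The space $S\cong\mathrm{Sym}^4\R^2$ is irreducible of dimension $5$. It is spanned by the lines $\bigwedge^4(v\otimes\R^4)$ with $0\ne v\in\R^2$, and any five distinct such lines span it. In particular $\SL_4(\R)$ fixes $S$ pointwise. So a four-dimensional subspace of $V_1$ whose exterior product lies in $S$ is $\SL_4(\R)$-stable, and has the form $v\otimes\R^4$.

A subspace is called \emph{rational} for a lattice if it is spanned by lattice vectors.

\begin{defi}\label{Adm}
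A lattice $\Lambda\subset V_1$ is admissible if it has the following properties.

\noindent$(i)$ Its vectors have algebraic coordinates.

\noindent$(ii)$ No subspace $v\otimes\R^4$ with $v\ne0$ is rational for $\Lambda$.

\noindent$(iii)$ The subspace $S$ is not rational for $\bigwedge^4\Lambda$.
\end{defi}

Write $\lambda_1(\Delta)\le\lambda_2(\Delta)\le\cdots$ for the successive minima of a lattice $\Delta$, and put
$$
\alpha(\Delta):=\prod_{i=1}^4\max\big(1,\lambda_i(\Delta)^{-1}\big).
$$
The rest of this section is devoted to the following estimate.

\begin{prop}\label{Mean}
If $\Lambda$ is admissible and $I\subset\R$ is a compact interval, then
$$
\sup_{M\ge1}\ \int_I\alpha(a_Mu_y\Lambda)^{1/2}\,dy<\infty .
$$
\end{prop}

\noindent The conclusion is false for $\Lambda=\Z^2\otimes\Z^4$, where the integral over $[0,1]$ has order $\log M$.

\subsection{A height function}
We use a version of the height function of Benoist and Quint \cite{BQ}, which refines that of \cite{EMM1}. We give the details because we need exponents arbitrarily close to $2$.

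Let $0<\ve<1$ and $\ve_\ell:=\ve^{\ell(N-\ell)}$. For nonzero $w\in\bigwedge^\ell V$ with $0<\ell<N$, define
$$
\varphi(w):=\min_{n\ge1}\big(\ve_\ell/|w_n|\big)^{1/n}\in(0,\infty]\quad\text{if }|w_0|\le\ve_\ell,
$$
and $\varphi(w):=0$ otherwise. For $R\ge1$ we then have $\varphi(w)\ge R$ if and only if $\|w\|_R\le\ve_\ell$.

Let $\Delta\subset V$ be a lattice of covolume at least $1$. The exterior product of a basis of a sublattice $W$ will be denoted by $w$, so that $|w|$ is the covolume of $W$. Define
$$
f(\Delta):=\max\big(1,\ \max_W\varphi(w)\big),
$$
where $W$ runs over the primitive sublattices of rank $0<\ell<N$. Only finitely many of them have $\varphi(w)\ge1$. For a given $\Delta$, we have $f(\Delta)=1$ once $\ve$ is small enough.

By Lemma \ref{Rep} $(i)$ there is an absolute constant $C\ge1$ such that
\begin{equation}\label{Lip}
\varphi(gw)\le C\|g\|\varphi(w),\qquad f(g\Delta)\le C\|g\|f(\Delta).
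\end{equation}
Sublattices of rank one show that
\begin{equation}\label{Short}
f(\Delta)\gg_\ve\lambda_1(\Delta)^{-1}\quad(V=V_1),\qquad f(\Delta)\gg_\ve\lambda_1(\Delta)^{-1/4}\quad(V=V_2).
\end{equation}

\begin{lemm}\label{Unique}
Let $f_0>1$, and let $\ve$ be sufficiently small in terms of $f_0$. If $f_0<f(\Delta)<\infty$, then in each rank at most one primitive sublattice satisfies $\varphi(w)\ge f(\Delta)/f_0$.
\end{lemm}

\begin{proof}
Put $R:=f(\Delta)/f_0$, and suppose that $W\ne W'$ are two such sublattices of rank $\ell$. Let $W^-:=W\cap W'$, and let $W^+$ be the primitive hull of $W+W'$. Their ranks are $\ell\mp j$ with $j\ge1$. For every $g\in G$ we have \cite[Lemma 5.6]{EMM1}
$$
|gw^-|\,|gw^+|\le|gw|\,|gw'|.
$$
The functions $|a_Ru_yw^\pm|^2$ are polynomials in $y$ of bounded degree. For such polynomials, the product of the suprema on $[0,1]$ is at most a constant times the supremum of the product. Lemma \ref{Rep} $(ii)$ therefore gives
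$$
\|w^-\|_R\|w^+\|_R\ll\|w\|_R\|w'\|_R\le\ve_\ell^2=\ve^{2j^2}\ve_{\ell-j}\ve_{\ell+j}.
$$
For one of the two signs, $\|w^\pm\|_R\ll\ve\,\ve_{\ell\pm j}$. If $\ve$ is small, it follows that $\|w^\pm\|_{2f_0R}<\ve_{\ell\pm j}$. This is impossible in rank $0$ or $N$, where the left side is at least $1$. In any other rank it gives $\varphi(w^\pm)\ge2f(\Delta)$, which is also impossible.
\end{proof}

\begin{lemm}\label{Drift}
Given $0<\delta\le\frac18$, there are an integer $R\ge2$ and a number $f_0>1$ with the following property. If $\ve$ is sufficiently small, $f_0<f(\Delta)<\infty$ and $\frac32\le\theta\le2$, then
$$
\frac1{R^2}\sum_{\nu=0}^{R^2-1}f\big(a_Ru_{\nu/R^2}\Delta\big)^\theta\le R^{\theta-2+\delta}f(\Delta)^\theta .
$$
\end{lemm}

\begin{proof}
Let $g_\nu:=a_Ru_{\nu/R^2}$. Suppose $0<\varphi(w)<\infty$, and let $n$ attain the minimum defining $\varphi(w)$. Then $\varphi(gw)\le(\ve_\ell/|gw_n|)^{1/n}$ for every $g$. Changing $y$ by at most $R^{-2}$ multiplies $a_Ru_y$ on the left by an element of norm at most $2$. Hence Lemma \ref{Rep} $(iii)$ yields
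\begin{equation}\label{Single}
\frac1{R^2}\sum_\nu\varphi(g_\nu w)^\theta\le C'R^{\theta-2}\varphi(w)^\theta,
\end{equation}
with $C'$ absolute. Choose $R$ so that $R^\delta\ge NC'$, and put $b:=2CR$ and $f_0:=b^2$.

By \eqref{Lip}, $f(g_\nu\Delta)\ge f(\Delta)/b>1$. So $f(g_\nu\Delta)=\varphi(g_\nu w)$ for some primitive $W\subset\Delta$, and $\varphi(w)\ge f(\Delta)/b^2$. By Lemma \ref{Unique}, fewer than $N$ sublattices satisfy the last inequality. Summing \eqref{Single} over them proves the lemma.
\end{proof}

To iterate this, regard $y\in[0,1)$ as a uniform random variable. Its digits $\nu_1,\nu_2,\dots$ in base $R^2$ are independent. Put
$$
\Delta_0:=\Delta,\qquad\Delta_j:=a_Ru_{\nu_j/R^2}\Delta_{j-1}.
$$
Then $\Delta_j=a_{R^j}u_{y_j}\Delta$, where $y_j$ is $y$ truncated to $j$ digits. Thus $a_{R^j}u_y\Delta=u_{y'}\Delta_j$ for some $y'\in[0,1]$.

\begin{coro}\label{Moments}
Suppose also that $\theta\le2-2\delta$. For every $\Delta$ with $f(\Delta)<\infty$, and all $j\ge0$ and $M\ge1$,
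$$
\E f(\Delta_j)^\theta\le R^{-\delta j}f(\Delta)^\theta+O_\delta(1),\qquad
\int_0^1f(a_Mu_y\Delta)^\theta dy\ll_\delta M^{-\delta}f(\Delta)^\theta+1 .
$$
\end{coro}

\begin{proof}
Lemma \ref{Drift} and \eqref{Lip} give $\E f(\Delta_j)^\theta\le R^{-\delta}\,\E f(\Delta_{j-1})^\theta+(2CRf_0)^2$. The first claim follows by induction. The second follows from the first and \eqref{Lip}, on taking $R^j\le M<R^{j+1}$.
\end{proof}

\subsection{Sublattices close to $S$}
The next lemma is an effective avoidance statement in the spirit of \cite{EMM2} and \cite{LMMS}. We obtain it by applying Corollary \ref{Moments} to a distorted copy of $\bigwedge^4\Lambda$.

\begin{lemm}\label{Avoid}
Let $\Lambda$ be admissible, of covolume at least $1$. There is a $\gamma>0$ such that, for all $M\ge1$ and $\rho>0$, the set of $y\in[0,1]$ for which $a_Mu_y\Lambda$ has a sublattice of rank four with
\begin{equation}\label{Close}
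|w|\le1,\qquad|w-w_4|\le\rho
\end{equation}
has measure $O_\Lambda(\rho^\gamma)$.
\end{lemm}

\begin{proof}
We may assume that $\rho\le1$ and that the set is not empty. Since $\Lambda$ is algebraic, Liouville's inequality provides an $A\ge1$ such that
\begin{equation}\label{Liouville}
x_n=0\quad\text{or}\quad|x_n|\gg|x|^{-A}
\end{equation}
for every $n$ and every nonzero $x$ in an exterior power of the lattice $\bigwedge^4\Lambda$.

Let $w$ satisfy \eqref{Close}, and put $x:=(a_Mu_y)^{-1}w\in\bigwedge^4\Lambda$. Then $|x|\ll M^4$ and $|x-x_4|\ll M^2\rho$. By $(ii)$ of Definition \ref{Adm} we have $x\notin S$, so \eqref{Liouville} gives
\begin{equation}\label{Mlarge}
M\gg\rho^{-1/(4A+2)}.
\end{equation}

For $H\ge1$, let $D$ act as $H^{-1}$ on $S$ and as $H^5$ on $S'$. It commutes with $G$, and $\Delta:=D\bigwedge^4\Lambda$ has covolume at least $1$. Moreover $|Dx|\gg H^{-5}|x|$ on every exterior power of $V_2$. We use the height function of $V_2$ with $\delta=\frac18$. We fix $\ve$ small enough for Lemma \ref{Drift}, and smaller than the covolume of every nonzero sublattice of $\bigwedge^4\Lambda$. We claim that
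\begin{equation}\label{Initial}
f(\Delta)\ll H^{5A+5}.
\end{equation}

Let $X$ be a proper nonzero primitive sublattice of $\bigwedge^4\Lambda$, with exterior product $x$. Suppose first that $\R X$ is $G$-stable, so that $x=x_0$. Then $\R X$ is the sum of its intersections with $S$ and $S'$. By $(iii)$ of Definition \ref{Adm} it is not $S$, so it meets $S'$ nontrivially. The determinant of $D$ on $\R X$ is therefore at least $H^{-5}H^5=1$. Hence $|Dx|>\ve$ and $\varphi(Dx)=0$.

Suppose next that $\R X$ is not stable. Then $x_n\ne0$ for some $n\ge1$. If $\varphi(Dx)\ge1$, then $|x|\ll H^5$, so $|Dx_n|\gg H^{-5A-5}$ by \eqref{Liouville}. This proves \eqref{Initial}.

Now take $H:=\rho^{-\gamma'}$ with $1/\gamma':=60(A+1)(4A+2)$. By \eqref{Mlarge}, \eqref{Initial} and Corollary \ref{Moments},
$$
\int_0^1f(a_Mu_y\Delta)^{3/2}dy\ll M^{-1/8}H^{15(A+1)/2}+1\ll1 .
$$
If \eqref{Close} holds, then $Dw$ is a nonzero vector of $a_Mu_y\Delta$ of length $\ll H^{-1}+H^5\rho\ll H^{-1}$. By \eqref{Short}, $f(a_Mu_y\Delta)\gg H^{1/4}$. Such $y$ have measure $O(H^{-3/8})$, so we may take $\gamma:=3\gamma'/8$.
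\end{proof}

\subsection{Proof of Proposition \ref{Mean}}
Admissibility is preserved when $\Lambda$ is multiplied by a positive integer or by $u_l$ with $l\in\Z$. We may thus assume that $I=[0,1]$ and that $\Lambda$ has covolume at least $1$. Let $\gamma$ be as in Lemma \ref{Avoid} and put $\beta:=2+\gamma/8$. Choose $0<\delta\le\min(\frac18,\frac\gamma7)$ so small that
\begin{equation}\label{Holder}
\frac3{2(2-2\delta)}+\frac1{2\beta}\le1 .
\end{equation}
Take $R$ and $f_0$ from Lemma \ref{Drift} for $V_1$. Fix $\ve$ small enough for that lemma, and so that $f(\Lambda)=1$. Implied constants may depend on these choices.

It suffices to bound $\E\,\alpha(\Lambda_J)^{1/2}$ independently of $J$. Put
$$
X:=\max\big(1,\lambda_1(\Lambda_J)^{-1}\big),\qquad Y:=\max\big(1,\lambda_4(\Lambda_J)^{-1}\big).
$$
Then $\alpha(\Lambda_J)^{1/2}\le X^{3/2}Y^{1/2}$. By \eqref{Short} and Corollary \ref{Moments}, $\E X^{2-2\delta}\ll1$. In view of \eqref{Holder} and H\"older's inequality, it remains to show that $\E Y^\beta\ll1$. This will follow from
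\begin{equation}\label{Tail}
\Pb\big(\lambda_4(\Lambda_J)\le\lambda\big)\ll\lambda^{2+\gamma/7}.
\end{equation}

By \eqref{Short} we can fix $0<\eta\le\frac14$ such that $\lambda_1(\Delta)\le2\eta$ implies $f(\Delta)>f_0$. We may assume $\lambda\le\eta$, and we define $i\ge0$ by $R^i\le\eta/\lambda<R^{i+1}$.

Suppose that $\lambda_4(\Lambda_J)\le\lambda$. For $0\le l\le\min(i,J)$, the lattice $\Lambda_{J-l}$ is the image of $\Lambda_J$ by an element of norm at most $2R^l$. It therefore has a nonzero vector of length at most $2\eta$, and so $f(\Lambda_{J-l})>f_0$. Since $f(\Lambda_0)=1$, we conclude that $i<J$ and that the event
$$
\mathcal F:=\big\{f(\Lambda_j)>f_0\ \text{ for }J-i\le j<J\big\}
$$
occurs.

Let $\mathcal E$ be the event that the first $J-i$ digits can be continued in such a way that $\lambda_4(\Lambda_J)\le\lambda$. For $y\in\mathcal E$, the lattice $a_{R^{J-i}}u_y\Lambda$ is the image of such a $\Lambda_J$ by an element of norm at most $4R^i$. The images of four independent vectors of length at most $\lambda$ span a sublattice with
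$$
|w|\le(4\eta)^4\le1,\qquad|w-w_4|\ll R^{2i}\lambda^4\ll\lambda^2 .
$$
The second bound uses that the weights in $S'$ are at most $2$. Lemma \ref{Avoid} gives $\Pb(\mathcal E)\ll\lambda^{2\gamma}$.

We now apply, in turn, \eqref{Short}, Lemma \ref{Drift} with $\theta=\frac32$ to each of the last $i$ steps, H\"older's inequality, and Corollary \ref{Moments} with $\theta=\frac74$. We obtain
\begin{align*}
\Pb\big(\lambda_4(\Lambda_J)\le\lambda\big)
&\ll\lambda^{3/2}\,\E\big(\mathbf 1_{\mathcal E}\mathbf 1_{\mathcal F}\,f(\Lambda_J)^{3/2}\big)\\
&\le\lambda^{3/2}R^{i(\delta-1/2)}\,\E\big(\mathbf 1_{\mathcal E}\,f(\Lambda_{J-i})^{3/2}\big)\\
&\ll\lambda^{2-\delta}\,\Pb(\mathcal E)^{1/7}\big(\E f(\Lambda_{J-i})^{7/4}\big)^{6/7}\ \ll\ \lambda^{2-\delta+2\gamma/7}.
\end{align*}
As $\delta\le\gamma/7$, this proves \eqref{Tail} and the proposition.\qed

\section{Theta sums and Hardy's function}\label{Analysis}

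In this section $F$ is one of the series of \S\ref{Families}, and $T\to\infty$. Implied constants may depend on $F$ and on the test functions.

\subsection{The mean of $|Z|$}

\begin{lemm}\label{Coeff}
We have $\sum_p|a_p|^2/p=\infty$ and $\int_T^{2T}|F(\frac12+it)|\,dt\ll T^{3/2+\epsilon}$.
\end{lemm}

\begin{proof}
For class zeta functions, the first claim holds because the primes of degree one in $\mathcal C$ have positive density.

For $L(s,\chi)$, let $\chi_1,\dots,\chi_4$ be the characters of the Galois closure obtained by composing $\chi$ with the norms to the conjugates of $k$. If $p$ splits completely and $\mathfrak P\mid p$, then $a_p=\sum_i\chi_i(\mathfrak P)$. Hence, as $s\to1^+$,
$$
\sum_{\mathfrak P}|a_p|^2p^{-s}=\sum_{i,j}\log|L(s,\chi_i\bar\chi_j)|+O(1).
$$
No $L$-function on the right vanishes at $1$, and those with $i=j$ have poles.

For $L(s,\pi)$, the bound $\Nm\mathfrak p^{7/64}$ on the Satake parameters \cite{BB} gives
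$$
\sum_p|a_p|^2p^{-s}=\sum_{\tau\in\mathrm{Gal}(k_0/\Q)}\log|L(s,\pi\times\widetilde\pi^\tau)|+O(1).
$$
Again no term on the right tends to $-\infty$ \cite{Sd}, and the term $\tau=1$ tends to $+\infty$ \cite{JS}.

In all cases $\sum_{n\le x}|a_n|^2\ll x^{1+\epsilon}$, by the divisor bound or by Rankin--Selberg theory. The approximate functional equation and the mean value theorem for Dirichlet polynomials \cite[Thms.\ 5.3 and 9.1]{IK} bound the integral of $|F(\frac12+it)|^2$ by $T^{2+\epsilon}$. The second claim follows by Cauchy's inequality.
\end{proof}

The following argument is a simple case of the idea behind Helson's inequality for Dirichlet series \cite{He}.

\begin{lemm}\label{Lower}
Let $\psi\in C_c^\infty(0,\infty)$ be nonnegative, with integral $1$. Then
$$
\frac1T\int|F(\tfrac12+it)|\,\psi(t/T)\,dt\longrightarrow\infty .
$$
\end{lemm}

\begin{proof}
Let $r>0$ be rational, and put $a_r:=0$ if $r\notin\Z$. We first show that
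\begin{equation}\label{Twist}
\frac1T\int F(\tfrac12+it)\,r^{it}\psi(t/T)\,dt\longrightarrow a_rr^{-1/2}.
\end{equation}
For $\frac12\le\sigma\le2$ consider
$$
K(\sigma):=\int F(\sigma+it)\,r^{\sigma-\frac12+it}\sum_{j=0}^J\frac1{j!}\Big(\frac{\sigma-\frac12}{iT}\Big)^j\psi^{(j)}(t/T)\,dt .
$$
Differentiate, use the Cauchy--Riemann equations, and integrate by parts. The sum telescopes, leaving $K'(\sigma)\ll T^{-J}\sup_{t\asymp T}|F(\sigma+it)|$. For large $J$ we deduce that $K(\frac12)=K(2)+O(1)$. Termwise integration shows that $K(2)/T\to a_rr^{-1/2}$, which is \eqref{Twist}.

Fix $P$, and consider the function $h(z):=\sum_{p\le P}a_pp^{-1/2}z_p$ on the torus $|z_p|=1$, with its probability measure. Let $\Psi$ be a Fej\'er mean of $h/|h|$. Then $|\Psi|\le1$, and every monomial of $\Psi$ has total degree one. At $z_p=p^{-it}$ such a monomial equals $r^{-it}$, where $r$ is either a prime or not an integer. So \eqref{Twist} gives
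$$
\frac1T\int F(\tfrac12+it)\,\overline{\Psi\big((p^{-it})_p\big)}\,\psi(t/T)\,dt\longrightarrow\int h\overline\Psi .
$$
Letting $\Psi$ tend to $h/|h|$, we see that the lower limit of the quantity in the lemma is at least $\|h\|_1$. Since $\|h\|_4^4\le2\|h\|_2^4$, H\"older's inequality gives $\|h\|_1\ge\|h\|_2/\sqrt2$. By Lemma \ref{Coeff} this tends to infinity with $P$.
\end{proof}

\subsection{The weight $J_T$}
Let $B$ be one of the algebras $\R$, $\R^2$ or $\C$, of dimension $m$. Let $B^\circ$ be the identity component of $B^*$, and write $\Tr$ and $\Nm$ for the trace and norm to $\R$. A \emph{test function} is a function $g\in C_c^\infty(B^\circ)$, assumed to be a product $g_1(\nu_1)g_2(\nu_2)$ if $B=\R^2$. With $c$ as in \eqref{Stirling}, define the entire function
$$
J_T(t):=\int_{B^\circ}g(\nu/T)\,\ex(-c\,\Tr\,\nu)\,(\Nm\nu)^{it}\,d^*\nu .
$$

\begin{lemm}\label{Criterion}
Suppose that for every test function $g$ we have
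\begin{equation}\label{Goal}
\int_\R F(\tfrac12+it)\,J_T(t)\,dt\ll1 .
\end{equation}
Then $F$ oscillates.
\end{lemm}

\begin{proof}
Putting $u:=t/T$, we have
$$
J_T(t)=T^{imt}\int g(\nu)\exp\!\big(iT(u\log\Nm\nu-2\pi c\,\Tr\,\nu)\big)\,d^*\nu .
$$
The phase has no critical point if $u\le0$. If $u>0$, its only critical point is the scalar $\nu=u/2\pi c$, and it is nondegenerate. For $u$ outside a suitable compact interval $U\subset(0,\infty)$, integration by parts gives $J_T(t)\ll_A(T+|t|)^{-A}$ for all $A$. For $u\in U$, stationary phase \cite[Thm.\ 7.7.5]{Ho} gives
$$
J_T(t)=C_B\,t^{-m/2}\Big(\frac t{2\pi ec}\Big)^{imt}\big(g(u/2\pi c)+O(1/T)\big),
$$
where $C_B\ne0$ is a constant.

Take $\psi$ as in Lemma \ref{Lower}, supported in $(1,1+\epsilon)$. Choose $g$ so that $g(u/2\pi c)=u^{m/2+i\kappa}\psi(u)$ for $u>0$. By \eqref{Stirling},
$$
J_T(t)=C_T\,T^{-m/2}\big(e^{i\vartheta(t)}\psi(t/T)+O(1/T)\big)\qquad(u\in U),
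$$
with $|C_T|=|C_B|$. Now \eqref{Goal} and Lemma \ref{Coeff} yield
$$
\int Z(t)\psi(t/T)\,dt\ll T^{m/2}+T^{1/2+\epsilon}\ll T .
$$
By Lemma \ref{Lower}, $Z$ must change sign in $(T,(1+\epsilon)T)$ when $T$ is large.
\end{proof}

\subsection{Cusp forms}
Here we use the boundedness of a cusp form, as Wilton did \cite{Wi}. The archimedean vector is a translate of a fixed one, as in the work of Michel and Venkatesh \cite{MV}.

\begin{lemm}\label{Cusp}
The bound \eqref{Goal} holds for $F(s)=L(s,\pi)$ and $B=k_0\otimes\R$.
\end{lemm}

\begin{proof}
Write $t(x):=\left(\begin{smallmatrix}x&0\\0&1\end{smallmatrix}\right)$, and use the additive character whose archimedean part is $\ex(\Tr\,\cdot)$. At an archimedean place, the Kirillov model of the smooth vectors contains all smooth compactly supported functions \cite[(3.8)]{JS}. At a finite place the local $L$-factor is a single zeta integral \cite[Thm.\ 2.18]{JL}. We may therefore choose a smooth cusp form $\phi$ in $\pi$ whose finite zeta integral is $L(s,\pi)$, and whose archimedean Whittaker function satisfies $W(t(\nu))=g(\nu)$.

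Let $\phi_T$ be the right translate of $\phi$ by the archimedean element $u_c\,t(1/T)$. Its archimedean Whittaker function takes the value $\ex(-c\,\Tr\,\nu)g(\nu/T)$ at $t(\nu)$. With a suitable Haar measure, Hecke's integral \cite[\S11]{JL} reads
$$
\int_{\A_{k_0}^*/k_0^*}\phi_T(t(x))\,|x|^{i\tau}\,d^*x=L(\tfrac12+i\tau,\pi)\,J_T(\tau)\qquad(\tau\in\R).
$$
By Fourier inversion, the integral in \eqref{Goal} is a constant multiple of the integral of $\phi_T(t(x))$ over the compact group of idele classes of norm one. It is therefore $O(\sup|\phi|)$.
\end{proof}

\subsection{The lattice attached to $k$}
Write $k_\infty:=k\otimes\R=P_1\times P_2$, where each $P_j$ is the algebra $\R^2$ or $\C$. This is possible in every signature. We write $x=(x_1,x_2)$ accordingly, and identify $k_\infty$ with $\R^4$ by real and imaginary parts. Let a bar denote the nontrivial automorphism of $P_j$, and put $Q_j(x):=x_j\bar x_j\in\R$. Thus $Q_1Q_2=\Nm$.

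Fix a lattice $L\subset k$ and nonzero real algebraic numbers $c_1,c_2$. Let $L^*\subset k$ be the dual of $L$ for the form $\langle x,x'\rangle:=\Tr(xx')$. To $(h,h^*)\in L\times L^*$ attach
\begin{equation}\label{rp}
r:=(h_1^*,\,c_2\bar h_2),\qquad p:=(c_1\bar h_1,\,h_2^*).
\end{equation}
The pairs $(r,p)$ form a lattice $\Lambda\subset k_\infty\times k_\infty=V_1$.

\begin{lemm}\label{Theta}
Let $y$ lie in a compact interval $I\subset(0,\infty)$, let $\phi$ lie in a bounded subset of $C_c^\infty(k_\infty)$, and let $b\in k_\infty$. Then, uniformly for $M\ge1$,
$$
\Theta:=\sum_{\xi\in L}\phi(\xi/M)\,\ex\big(c_1yQ_1(\xi)+c_2y^{-1}Q_2(\xi)+\langle b,\xi\rangle\big)\ll M^2\alpha(a_Mu_y\Lambda)^{1/2}.
$$
\end{lemm}

\begin{proof}
The differencing argument is standard (cf.\ \cite{BGHM}). The polar form of the quadratic phase is $\langle\xi,Ah\rangle$, where $Ah:=(c_1y\bar h_1,\,c_2y^{-1}\bar h_2)$. Expanding the square and using Poisson summation, we find
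\begin{align*}
|\Theta|^2&\le\sum_{h\in L}\Big|\sum_{\xi\in L}\phi\Big(\frac{\xi+h}M\Big)\overline{\phi\Big(\frac\xi M\Big)}\,\ex\big(\langle\xi,Ah\rangle\big)\Big|\\
&\ll M^4\sum_{\substack{h\in L\\|h|\ll M}}\ \sum_{h^*\in L^*}\big(1+M|h^*-Ah|\big)^{-9}\ \ll\ M^4\sum_{z\in\Gamma}(1+|z|)^{-9}.
\end{align*}
Here $\Gamma$ is the lattice of pairs $(x,x')=\big(M(h^*-Ah),\,h/M\big)$.

As $A$ is symmetric, the symplectic form on $k_\infty\times k_\infty$ defined by $\langle\,,\rangle$ is integral on $\Gamma$. It cannot vanish on a five-dimensional subspace, so $\lambda_5(\Gamma)\gg1$. A ball of radius $\rho\ge1$ about the origin thus contains $\ll\prod_i(1+\rho/\lambda_i(\Gamma))\ll\rho^8\alpha(\Gamma)$ points of $\Gamma$. Hence $|\Theta|^2\ll M^4\alpha(\Gamma)$.

Finally, \eqref{rp} gives
$$
M(r-yp)=(x_1,\,-yx_2),\qquad p/M=\big(c_1\bar x'_1,\ c_2y^{-1}\bar x'_2+M^{-2}x_2\big).
$$
So $a_Mu_y\Lambda$ is the image of $\Gamma$ by a linear map which is bounded and has bounded inverse. It follows that $\alpha(\Gamma)\asymp\alpha(a_Mu_y\Lambda)$.
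\end{proof}

\begin{lemm}\label{Irrational}
If $k$ has no real quadratic subfield, then $\Lambda$ is admissible.
\end{lemm}

\begin{proof}
The coordinates of $\Lambda$ are visibly algebraic. Let $t\in k$ have norm $1$, and put $\eta:=Q_1(t)=Q_2(t)^{-1}$. The map $(h,h^*)\mapsto(th,t^{-1}h^*)$ preserves $\Q\Lambda$. Since $t_1^{-1}=\eta^{-1}\bar t_1$ and $t_2^{-1}=\eta\bar t_2$, it acts by
\begin{equation}\label{Torus}
(r,p)\longmapsto(\eta^{-1}Dr,\,Dp),
\end{equation}
where $D$ is multiplication by $(\bar t_1,\eta\bar t_2)$. As $\det D=\eta^2$, its eigenvalues on $S$ are $\eta^j$ for $-2\le j\le2$.

Number the embeddings $\tau_i:k\to\C$ so that $Q_1=\tau_1\tau_2$ and $Q_2=\tau_3\tau_4$. For $x\in k^*$ take $t:=x^4/\Nm x$, so that $\eta=(Q_1(x)/Q_2(x))^2$. If $S$ were rational, the trace of \eqref{Torus} on $S$ would be rational. That is,
$$
\sum_{j=-2}^2\Big(\frac{\tau_1(x)\tau_2(x)}{\tau_3(x)\tau_4(x)}\Big)^{2j}\in\Q\qquad(x\in k^*).
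$$
The points $(\tau_i(x))_i$ are Zariski dense in $\C^4$. So this Laurent polynomial would be invariant under the Galois permutations of the $\tau_i$, which would then preserve the partition $\{\tau_1,\tau_2\},\{\tau_3,\tau_4\}$. The stabilizer of $\{\tau_1,\tau_2\}$ would have index two, and would contain both complex conjugation and the stabilizer of $\tau_1$. Its fixed field would be a real quadratic subfield of $\tau_1(k)$. This proves $(iii)$ of Definition \ref{Adm}.

For $(ii)$, note that a nonzero element of $k$ has no zero coordinate. Hence neither $r=0$ nor $p=0$ contains a nonzero vector of $\Lambda$. Suppose some other subspace $v\otimes\R^4$ were rational. Applying the powers of \eqref{Torus} for a $t$ with $|\eta|\ne1$, we would get infinitely many rational subspaces of this form. Their exterior products span $S$, contradicting $(iii)$.
\end{proof}

\begin{prop}\label{Hecke}
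Suppose that $k$ has no real quadratic subfield. Then \eqref{Goal} holds for $F(s)=L(s,\chi)$ and $B=\R^2$.
\end{prop}

\begin{proof}
Put $M:=\sqrt T$. The homomorphism $(Q_1,Q_2)$ from $k_\infty^*$ to $B^*$ is a submersion whose image contains $B^\circ$. We can therefore choose $\phi\in C_c^\infty(k_\infty^*)$ so that the measure $\phi(x)\chi_\infty(x)|\Nm x|^{1/2}d^*x$ has image $g(\nu)\,d^*\nu$. Define
$$
\Phi_\infty(x):=\phi(x/M)\,\ex\big(-cQ_1(x)-cQ_2(x)\big).
$$
Then, for all $t\in\C$,
$$
\int_{k_\infty^*}\Phi_\infty(x)\chi_\infty(x)|\Nm x|^{\frac12+it}\,d^*x=\chi_\infty(M)\,M^2J_T(t).
$$
Fix a Schwartz--Bruhat function $\Phi_f$ on the finite adeles whose zeta integral is $L(s,\chi)$ \cite{Ta}, and let $\Phi:=\Phi_f\otimes\Phi_\infty$.

Apply Mellin inversion to the global zeta integral of $\Phi$ on $\re(s)=2$, and move the line to $\re(s)=\frac12$. A pole of $L(s,\chi)$, if there is one, contributes $O(1)$, because $J_T(t)\ll_AT^{-A}$ for each fixed complex $t$. We obtain
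\begin{equation}\label{Unfold}
M^2\Big|\int_\R L(\tfrac12+it,\chi)J_T(t)\,dt\Big|\ll1+\int_{\A_k^1/k^*}\Big|\sum_{\xi\in k}\Phi(\xi z)\Big|\,dz,
\end{equation}
where $\A_k^1$ is the group of ideles of norm one.

By the finiteness of the class number and the unit theorem, $\A_k^1/k^*$ is covered by finitely many sets
$$
\big\{(av,\rho h)\,\big|\,v\in\widehat{\mathcal O}_k^*,\ h\in\Omega\big\}.
$$
Here $a$ is a finite idele, $\rho:=|a|^{-1/4}$ is a positive algebraic number, and $\Omega\subset\{|\Nm h|=1\}$ is compact.\footnote{\ One may take for $\Omega$ the norm one slice of the closed cones of a Shintani domain, multiplied by all signs. Only its compactness is used.}

As $v$ varies, $\xi\mapsto\Phi_f(\xi av)$ runs over finitely many functions. Each is supported on a lattice $L\subset k$, and on $L$ it is a finite combination of characters $\ex(\langle b,\xi\rangle)$. For $h\in\Omega$ put $y:=|Q_1(h)|$. Then $Q_1(h)=\pm y$ and $Q_2(h)=\pm y^{-1}$, and $y$ lies in a compact interval $I\subset(0,\infty)$. The image of the Haar measure on $\Omega$ under $h\mapsto y$ is at most a constant times $dy$.

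The inner sum in \eqref{Unfold} is thus a bounded combination of the sums $\Theta$ of Lemma \ref{Theta}, with weight $x\mapsto\phi(\rho hx)$ and with $c_1,c_2\in\{\pm c\rho^2\}$. Only finitely many lattices $\Lambda$ occur, and they are admissible by Lemma \ref{Irrational}. By Lemma \ref{Theta} and Proposition \ref{Mean}, the right side of \eqref{Unfold} is
$$
\ll1+M^2\sum_\Lambda\int_I\alpha(a_Mu_y\Lambda)^{1/2}\,dy\ll M^2.\qedhere
$$
\end{proof}

\subsection{End of proof of Theorem \ref{Main}}
Part $(iii)$ follows from Lemmas \ref{Criterion} and \ref{Cusp}.

Suppose that $k$ has no real quadratic subfield. Then $(i)$ follows from Lemma \ref{Criterion} and Proposition \ref{Hecke}. The series in $(ii)$ is a linear combination of the $L$-functions of the class group characters, and all of these have the same $q$ as that series. So it too satisfies \eqref{Goal}, and $(ii)$ follows.

Suppose now that $k$ contains a real quadratic field $k_0$. If $\chi$ does not factor through $\Nm_{k/k_0}$, then $L(s,\chi)=L(s,\pi)$ for a unitary cuspidal representation $\pi$ of $\GL_2(\A_{k_0})$ \cite[\S12]{JL}. By $(iii)$ it oscillates.

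There remains the case $\chi=\chi_0\circ\Nm_{k/k_0}$. Then $L(s,\chi)$ is the product of $L(s,\chi_0)$ with another Hecke $L$-function of $k_0$, which has no pole on the critical line. If $\chi_0$ does not factor through $\Nm_{k_0/\Q}$, then $L(s,\chi_0)$ is the $L$-function of a cuspidal representation of $\GL_2(\A_\Q)$, and $(iii)$ applies to it. Otherwise $L(s,\chi_0)$ is a product of two Dirichlet $L$-functions, translated in the imaginary direction, and Hardy's theorem for these is classical \cite{Se}. In either case $L(s,\chi)$ has infinitely many zeros on the critical line.\qed

\end{document}
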